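\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\pp}{\bar\partial}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\bE}{\mathbf E}
\newcommand{\DD}{\mathbb D}
\newcommand{\FF}{\mathbb F}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title[The Donaldson--Uhlenbeck compactification]{On the Donaldson--Uhlenbeck compactification over non-algebraic surfaces}
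\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Donaldson--Uhlenbeck compactification of the instanton moduli space over any compact K\"ahler surface is a compact complex space, in every rank. Over an arbitrary compact complex surface, it is a complex space away from the reducible ideal instantons. This settles the K\"ahler case and the irreducible case of a question of Buchdahl, Teleman and Toma. The main step is to realize Uhlenbeck convergence as convergence in a flat family of sheaves, with no polarization.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a compact connected complex surface with a Gauduchon form $\omega$, that is, a positive $(1,1)$-form with $\partial\pp\omega=0$. Stability will always mean slope stability with respect to $\omega$. Fix an integer $r\geq2$, a holomorphic line bundle $\mathcal L$ and an integer $c$. Let $\M_k$ be the set of isomorphism classes of polystable bundles of rank $r$ with determinant $\mathcal L$ and $c_2=k$, and let $\M_k^{\rm st}$ be the subset of stable bundles. The Kobayashi--Hitchin correspondence \cite{Do85,UY,Bu88,LT} identifies $\M_k$ with a moduli space of projectively anti-self-dual connections. The space of \emph{ideal instantons}
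\begin{equation}
\Mb=\bigsqcup_{\ell\geq0}\M_{c-\ell}\times\mathrm{Sym}^\ell X
\end{equation}
is compact and metrizable in the topology of Uhlenbeck convergence; see Section \ref{sec-ideal}. The closure of $\M_c$ in $\Mb$ is the \emph{Donaldson--Uhlenbeck compactification}. We write $\Mb^*$ for the set of irreducible ideal instantons, namely the pairs $(E,Z)\in\Mb$ with $E$ stable.

A semistable torsion-free sheaf $F$ of rank $r$ with determinant $\mathcal L$ and $c_2=c$ determines an ideal instanton $\gamma(F)$. It consists of the double dual of the Jordan--H\"older graded sheaf of $F$ and the cycle along which that sheaf is singular. The families of sheaves in the statements below have these invariants.

\subsection{Main results}
The space $\M_c^{\rm st}$ is a complex space, and we give it its reduced structure. Our first theorem extends this structure across all the bubbling strata.

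\begin{theorem}\label{thm-kahler}
Suppose $\omega$ is K\"ahler. Then $\Mb$ has a natural structure of compact reduced complex space with the following properties.
\begin{enumerate}
\item The complements of $\M_c$ and of $\M_c^{\rm st}$ are analytic subsets, and the structure induced on $\M_c^{\rm st}$ is the usual one.
\item For every flat family $\cF$ of semistable torsion-free sheaves over a weakly normal complex space $S$, the map $s\mapsto\gamma(\cF_s)$ is holomorphic.
\end{enumerate}
In particular, the Donaldson--Uhlenbeck compactification is a compact complex space.
\end{theorem}

The structure is natural in the following sense. A continuous function on an open subset of $\Mb$ is holomorphic if and only if it is holomorphic on $\M^{\rm st}_c$ and pulls back to a holomorphic function under all the maps in (2).

\begin{theorem}\label{thm-gauduchon}
For any compact complex surface and any Gauduchon form, $\Mb^*$ is open in $\Mb$ and has a natural structure of reduced complex space. The complement of $\M_c^{\rm st}$ in it is analytic, the structure induced on $\M_c^{\rm st}$ is the usual one, and $\gamma$ is holomorphic on flat families of stable torsion-free sheaves over weakly normal bases.
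\end{theorem}

When $X$ is projective and $\omega$ is a Hodge metric, a complex structure on the compactification was constructed in rank two by J.~Li \cite{Li}; see also Morgan \cite{Mo}. Greb, Sibley, Toma and Wentworth \cite{GSTW} treated all ranks on projective manifolds of any dimension, and Tajakka \cite{Ta} gave a description by Bridgeland stability. These constructions obtain their coordinates from ample curves, whereas a non-algebraic surface may contain no curve at all.

Buchdahl, Teleman and Toma \cite{BTT2} asked whether the complex structure of the instanton moduli space extends to the compactification on an arbitrary Gauduchon surface. They answered this for $SU(2)$-instantons with $c_2=1$ on class VII surfaces, and in \cite{BTT1} they proved that $\gamma$ is continuous in rank two. Over non-K\"ahler surfaces the whole compactification need not be a complex space \cite{BTT1,BTT2}. Theorem \ref{thm-gauduchon} shows that this failure is confined to the reducible points. For K\"ahler surfaces, the bubble-free part $\M_c$ is covered by the work of Buchdahl and Schumacher \cite{BS1,BS2}. To our knowledge, Theorem \ref{thm-kahler} was open for non-projective surfaces, even in rank two.

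Both theorems rest on the following comparison of gauge-theoretic and complex analytic limits. For a torsion-free sheaf $F$, let $C_F$ be the zero-cycle of $F^{**}/F$.

\begin{theorem}\label{thm-flat}
Let $\omega$ be any Gauduchon form and let $(E_i,Z_i)\to(E,Z)$ in $\Mb$. Choose subsheaves $F_i\subset E_i$ with $F_i^{**}=E_i$ and $C_{F_i}=Z_i$. After passing to a subsequence, there are a subsheaf $F\subset E$ with $F^{**}=E$ and $C_F=Z$, a flat family $\cF$ over a complex space $S$, and points $s_i\to s_\infty$ of $S$, such that $\cF_{s_i}\cong F_i$ and $\cF_{s_\infty}\cong F$.
\end{theorem}

\begin{corollary}\label{cor-proper}
On any compact Gauduchon surface, $\gamma$ is a proper map from the moduli space of stable torsion-free sheaves with invariants $(r,\mathcal L,c)$ onto $\Mb^*$. In particular, this moduli space is compact if there are no reducible ideal instantons.
\end{corollary}

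Compactness of this kind on non-algebraic surfaces was proved by Toma \cite{To} under restrictions on the Chern classes. A different description of bubbling sequences, by blowing up $X$, is due to Buchdahl \cite{Bu99}.

\subsection{Ideas of the proof}
The mechanism behind Theorem \ref{thm-flat} comes from the work of Zhang and Zhou \cite{ZZ} on constant scalar curvature K\"ahler surfaces. They combine Riemann--Roch with an energy identity to show that the constant term of the Hilbert polynomial does not jump in a bubbling limit. This identifies the geometric limit with the flat limit, without a uniform lower bound for Bergman functions.

In our situation there is no Hilbert polynomial on $X$. We therefore cut out the sheaf near each bubbling point and transplant it to $\mathbb P^1\times\mathbb P^1$. There, the limits of holomorphic sections define a subsheaf of the trivial bundle. The energy identity shows that its Hilbert polynomial is that of the sequence, so it is the limit in the Quot scheme. As in \cite{ZZ}, no uniform generation estimate near the bubbles is needed. In the projective case, Quot limits and Uhlenbeck limits were compared in \cite{Li,GSTW}.

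To obtain coordinates, we remove small bidiscs around the bubbling points. The remaining region is pseudoconcave, so the $\pp$-operators on it can be put in a normal form. This is a version with boundary of the slice used in \cite{BS1}. The normal form is a representation of a quiver, and its traces determine the polystable bundle. The position of the bubbles is recorded by integrating holomorphic functions against the second Chern character. Together these functions separate nearby ideal instantons and are holomorphic in flat families. Theorem \ref{thm-flat} then shows that finitely many of them map a neighborhood in $\Mb$ homeomorphically onto an analytic set.

\subsection{Outline of the paper}
Section \ref{sec-prelim} collects standard material and a Hartogs estimate. Section \ref{sec-chern} introduces the localized Chern character. We prove Theorem \ref{thm-flat} in Section \ref{sec-flat} and construct the coordinates in Section \ref{sec-coord}. The remaining results are proved in Section \ref{sec-complex}, and Section \ref{sec-disc} lists some questions.

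\subsection*{Notation and conventions}
\begin{itemize}
\item A \emph{sheaf} is a torsion-free coherent sheaf, unless it is a sheaf of functions or is written as a quotient or a homology sheaf. Bases of families are reduced. We put $\mu=\deg\mathcal L/r$.
\item $D(t)=\{|z|<t,|w|<t\}$. The \emph{shell} is $\overline{D(3)}\setminus D(1)$. We fix a cut-off function $\chi$ with compact support in $D(3)$ and equal to $1$ near $\overline{D(2)}$.
\item Given a finite set $P\subset X$, we choose disjoint coordinate bidiscs $D_p(4)$ centered at its points. We put $X_t=X\setminus\bigcup_pD_p(t)$ and $X'=X_1$.
\item $H^6$ is the Sobolev space of order six. In real dimension four it is an algebra contained in $C^3$.
\item Connections on holomorphic bundles are of class $C^2$ and have $(0,1)$-part $\pp$. For a connection with curvature $\Theta$ we put $\kappa=\frac1{8\pi^2}\tr(\Theta\wedge\Theta)$. This form represents $-\mathrm{ch}_2$.
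\end{itemize}

\section{Preliminaries}\label{sec-prelim}

\subsection{Ideal instantons}\label{sec-ideal}
A holomorphic bundle is polystable if and only if it carries a Hermitian--Einstein connection $A$. This connection is unique up to isomorphism, and all holomorphic endomorphisms are parallel \cite{Bu88,LT}. The self-dual part $\Theta_A^+$ is a constant multiple of $\omega\cdot\mathrm{Id}$ determined by the slope, and
\begin{equation}\label{eq-energy}
\|\Theta_A\|^2_{L^2}=8\pi^2\int_X\kappa(A)+2\|\Theta_A^+\|_{L^2}^2.
\end{equation}

By definition, $(E_i,Z_i)\to(E,Z)$ in $\Mb$ if the following hold.
\begin{itemize}
\item Over an exhaustion of $X\setminus|Z|$ there are unitary identifications of $E_i$ with $E$ under which $A_i\to A$ in $C^\infty_{loc}$.
\item The \emph{energy identity} $\kappa(A_i)+Z_i\rightharpoonup\kappa(A)+Z$ holds in the sense of measures.
\end{itemize}
In particular, the points of $Z_i$ approach $|Z|$. We use the theorems of Uhlenbeck \cite{Uh1,Uh2} in the following form; see \cite[Section 4.4]{DK}.

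\begin{theorem}\label{thm-uhl}
The space $\Mb$ is compact and metrizable. Moreover, any sequence of Hermitian--Einstein connections of fixed rank, with bounded slopes and curvature bounded in $L^2$, has a subsequence that converges modulo gauge in $C^\infty_{loc}$ outside a finite set. The limit extends to a Hermitian--Einstein connection on a bundle over $X$.
\end{theorem}

\subsection{Sheaves and families}\label{sec-sheaves}
A sheaf $F$ is locally free outside $|C_F|$, and $c_2(F)=c_2(F^{**})+\deg C_F$. It has a filtration whose quotients are stable sheaves of non-increasing slopes \cite{Br,HL}. If $F$ is semistable, we write $\gr F$ for the sum of the quotients and put
\[
\gamma(F)=\big((\gr F)^{**},C_{\gr F}\big).
\]
If $F^{**}$ is polystable, we may filter by its summands, and then $\gamma(F)=(F^{**},C_F)$. Every ideal instanton arises in this way.

Let $\cF$ be a flat family of sheaves over $S$ and let $s_0\in S$. We use two standard facts, valid for $s$ near $s_0$.
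\begin{itemize}
\item Over a compact set where $\cF_{s_0}$ is locally free, there are smooth isomorphisms $\cF_{s_0}\to\cF_s$ that depend holomorphically on $s$ and equal the identity at $s_0$. They are obtained by a partition of unity on $X$.
\item Near a closed bidisc there are presentations, holomorphic in $s$,
\begin{equation}\label{eq-pres}
0\to\cO^n\xrightarrow{\ \varphi\ }\cO^{n+r}\xrightarrow{\ q\ }\cF_s\to0.
\end{equation}
This is because a torsion-free sheaf on a surface has homological dimension at most one.
\end{itemize}

We also use the Koszul--Malgrange theorem with estimates. If $\pp+a$ is integrable near the closure of a product of bounded planar domains and $a$ is small, then $\pp g+ag=0$ has a solution $g$ close to the identity. The proof in \cite[Section 2.2.2]{DK} is by contraction, one variable at a time. So $g$ depends holomorphically on parameters, and $g\to\mathrm{Id}$ smoothly as $a\to0$.

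\subsection{A Hartogs estimate}
\begin{lemma}\label{lem-hartogs}
Let $E$ be a holomorphic bundle on a compact complex surface $X$, and let $P\subset X$ be finite.
\begin{enumerate}
\item If $u$ and $\pp u$ are of class $H^6$ on $X'$, then
\[
\|u\|_{H^6(X')}\leq C\big(\|\pp u\|_{H^6(X')}+\|u\|_{L^2(X_{3/2})}\big).
\]
\item Let $\pp u_i+a_iu_i=0$ on an exhaustion of $X\setminus P$, with $a_i\to0$ in $C^\infty_{loc}$. Suppose $\|u_i\|_{L^2(\Omega)}=1$ for a fixed open set $\Omega\Subset X\setminus P$. Then a subsequence converges in $C^\infty_{loc}(X\setminus P)$ to a nonzero element of $H^0(X,E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Interior elliptic estimates control $u$ on $X_2$. Suppose $1<|w|<2$. The whole disc $\{|z|<3\}\times\{w\}$ lies in $X'$. Take a cut-off function $\theta(z)$ supported in this disc and equal to $1$ for $|z|\leq5/2$. Then $\theta u$ is the convolution in $z$ of $1/(\pi z)$ with $\theta\,\partial_{\bar z}u+u\,\partial_{\bar z}\theta$. This convolution is bounded in $H^6$ on bounded sets, and the second term is supported in $X_2$. So $u$ is controlled on $\{|z|<2,\ 1<|w|<2\}$. Exchanging $z$ and $w$ proves (1).

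For (2), apply (1) to the bidiscs shrunk by a small factor $t$, and absorb $a_i$. This gives $\|u_i\|_{H^6(X_t)}\leq C_t\|u_i\|_{L^2(X_{3t/2})}$. The right side is bounded. Otherwise, after normalizing, we would obtain a nonzero holomorphic section vanishing on $\Omega$. Hence a subsequence converges, and the limit extends across $P$ by Hartogs' theorem.
\end{proof}

\subsection{Complex spaces}
A holomorphic map $h:S\to B$ is \emph{semi-proper} if, for every compact $C\subset B$, the set $C\cap h(S)$ is the image of a compact set.

\begin{theorem}[Kuhlmann \cite{Kuh}]\label{thm-kuh}
The image of a semi-proper holomorphic map between complex spaces is an analytic subset.
\end{theorem}

On a reduced complex space $Y$, the continuous functions with analytic graph form a coherent $\cO_Y$-algebra $\widehat\cO_Y$. It defines the weak normalization of $Y$, which is homeomorphic to $Y$. One calls $Y$ weakly normal if $\widehat\cO_Y=\cO_Y$. Holomorphic maps from weakly normal spaces to $Y$ lift to the weak normalization \cite{AN}. We also use that decreasing sequences of analytic sets, and increasing sequences of coherent subsheaves of a coherent sheaf, are stationary near compact sets \cite{GR}.

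\section{The localized Chern character}\label{sec-chern}

Let $F$ be a sheaf near $\overline{D(3)}$ whose singular points lie in $D(1)$, and let $\nabla$ be a connection on $F$ over the shell. Choose a connection $\widetilde\nabla$ on $F^{**}$ that agrees with $\nabla$ outside $D(2)$. For a holomorphic function $f$, define
\begin{equation}
I_f(F,\nabla)=\int\chi f\,\kappa(\widetilde\nabla)+f(C_F),
\end{equation}
where $f(\sum n_xx)=\sum n_xf(x)$.

\begin{proposition}\label{prop-I}
The number $I_f(F,\nabla)$ does not depend on $\widetilde\nabla$, and it has the following properties.
\begin{enumerate}
\item Let $0\to F'\to F\to F''\to0$ be an exact sequence of such sheaves, with $\nabla$ preserving $F'$. Then $I_f(F)=I_f(F')+I_f(F'')$ for the induced connections.
\item Suppose $F$ is presented as in \eqref{eq-pres}. If $\varphi$, $q$ and $\nabla$ vary continuously in $C^2$ over the shell, then $I_f$ varies continuously. If they vary holomorphically, so does $I_f$.
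\item Let $(E_i,Z_i)\to(E,Z)$, with $|Z|$ disjoint from the shell. Let $F_i\subset E_i$ and $F\subset E$ have cycles $Z_i$ and $Z$. If $\nabla_i\to\nabla$ in $C^2$ over the shell, then $I_f(F_i,\nabla_i)\to I_f(F,\nabla)$.
\end{enumerate}
\end{proposition}

The proof uses a residue formula of Baum--Bott type \cite{BB}.

\begin{lemma}\label{lem-res}
Let $G_\bullet$ be a bounded complex of holomorphic bundles near $\overline{D(3)}$, exact outside $D(1)$. Let $\nabla_j$ be connections on $G_j$ that commute with the differentials outside $D(2)$. Then
\[
-\sum_j(-1)^j\int\chi f\,\kappa(\nabla_j)=\sum_{j,x}(-1)^j\,\mathrm{length}\,H_j(G_\bullet)_x\cdot f(x).
\]
\end{lemma}

\begin{proof}
The form $\sum(-1)^j\kappa(\nabla_j)$ vanishes outside $D(2)$. For two choices of connections, these forms differ by $d\tau$, where the transgression form $\tau$ vanishes outside $D(2)$. The differences of the connections have type $(1,0)$ and the curvatures have no $(0,2)$-part, so $\tau$ has type $(3,0)+(2,1)$. Hence $\int f\,d\tau=-\int\partial f\wedge\tau=0$, and the left side does not depend on the connections.

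It follows that the left side vanishes on exact complexes and is additive under mapping cones. The same is true of the right side. A complex with homology of finite length is obtained from Koszul complexes of points by shifts, cones and quasi-isomorphisms. So it suffices to treat the Koszul complex of a point $x$. Choose connections that are invariant under rotations about $x$ and commute with the differentials outside a small ball. The form $-\sum(-1)^j\kappa(\nabla_j)$ is then rotation invariant and compactly supported. Its integral is $\mathrm{ch}_2(\cO_x)=1$. The mean value property of $f$ gives the formula.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-I}]
Independence of $\widetilde\nabla$ is Lemma \ref{lem-res} for the identity map of $F^{**}$.

For (1), the complex $(F')^{**}\to F^{**}\to(F'')^{**}$ has homology only at the last term. By the snake lemma, the cycle of this homology is $C_{F'}+C_{F''}-C_F$. Now apply Lemma \ref{lem-res}.

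For (2), split $q$ smoothly over the shell, so that $\cO^{n+r}\cong\cO^n\oplus F$ there. The splitting can be chosen to vary continuously, or holomorphically, with the data. Give $\cO^{n+r}$ the connection whose $(1,0)$-part is $\partial\oplus\nabla^{1,0}$. Multiply its connection form by a fixed cut-off function that vanishes near $\overline{D(1)}$ and equals $1$ outside $D(2)$, and call the result $\nabla'$. Lemma \ref{lem-res}, applied to $\cO^n\to\cO^{n+r}\to F^{**}$, gives
\[
I_f(F,\nabla)=\int\chi f\,\kappa(\nabla').
\]
The right side depends on the data as claimed.

For (3), choose $\widetilde\nabla_i$ by interpolating between $A_i$ and $\nabla_i$ on the shell. Then $\kappa(\widetilde\nabla_i)-\kappa(A_i)$ is supported in the shell and converges uniformly. The remaining term $\int\chi f\,(\kappa(A_i)+Z_i)$ converges by the energy identity.
\end{proof}

\section{Convergence in a flat family}\label{sec-flat}

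\subsection{Twisted presentations}
We describe sheaves by smooth data, using a special case of Block's flat superconnections \cite{Bl}.

\begin{definition}
A \emph{twisted presentation} consists of smooth bundles $K,V$ on $X$ with $(0,1)$-connections $\pp_K,\pp_V$, a smooth map $\varphi:K\to V$ that is injective outside a finite set, and a form $\beta\in\Omega^{0,2}(\Hom(V,K))$, such that
\[
\pp_V\varphi=\varphi\pp_K,\qquad\pp_V^2=\varphi\beta,\qquad\pp_K^2=\beta\varphi.
\]
\end{definition}

These equations say that the operator $\DD(k,v)=(-\pp_Kk-\beta v,\ \varphi k+\pp_Vv)$ on $\Omega^{0,*}(K[1]\oplus V)$ has square zero. The \emph{sheaf of} $\DD$ is its cohomology sheaf in degree zero. Where $\varphi$ is injective, it is the bundle $V/\varphi(K)$ with the induced holomorphic structure. Where $\beta=0$, it is the cokernel of the holomorphic map $\varphi$, by the Dolbeault lemma.

\begin{lemma}\label{lem-kur}
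Let $\DD$ be a twisted presentation. There is a flat family of sheaves $\cF$ over a pointed complex space $(S,0)$, with $\cF_0$ the sheaf of $\DD$, that has the following property. For each neighborhood $S'$ of $0$, the sheaf of any twisted presentation sufficiently close to $\DD$ in $C^\infty$ is isomorphic to $\cF_s$ for some $s\in S'$.
\end{lemma}

\begin{proof}
Consider the graded Lie algebra $L=\Omega^{0,*}(\End(K[1]\oplus V))$ with differential $[\DD,\cdot]$. It is an elliptic complex, since the differential differs from a $\pp$-operator by terms of order zero. Nearby presentations are small solutions $\alpha\in L^1$ of $(\DD+\alpha)^2=0$. Invertible elements of $L^0$ act on them without changing the sheaf. Kuranishi's argument \cite{Ku} therefore gives an analytic germ $S\subset H^1(L)$ and smooth solutions $\alpha(s)$, holomorphic in $s$. Every small solution is equivalent to some $\alpha(s)$ with $s$ small.

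It remains to see that the sheaves of $\DD+\alpha(s)$ form a flat family. Away from the points where $\varphi$ degenerates, they form a holomorphic family of bundles. Near one of these points, a form $\eta\in\Omega^{0,1}(\Hom(V,K))$ defines an equivalence that replaces $(\pp_K,\pp_V,\beta)$ with
\[
(\pp_K+\eta\varphi,\ \pp_V+\varphi\eta,\ \beta+\pp\eta+\eta\varphi\eta).
\]
In top degree, $\pp$ has a right inverse given by convolution, with no compatibility condition. So on a small ball the equation $\beta+\pp\eta+\eta\varphi\eta=0$ is solved by contraction, holomorphically in $s$. The new operators are integrable. By the Koszul--Malgrange theorem, $\varphi_s$ becomes a matrix holomorphic in all variables.

For each small $s$, the degeneracy locus of this matrix is a compact analytic subset of the ball, hence finite. So the cokernel is flat over $S$ with torsion-free fibers. Near the boundary of the ball it agrees with the family of bundles $V/\varphi_s(K)$, and the two families glue.
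\end{proof}

By Lemma \ref{lem-kur}, Theorem \ref{thm-flat} follows from the next statement.

\begin{theorem}\label{thm-twisted}
In the setting of Theorem \ref{thm-flat}, after passing to a subsequence, there are a subsheaf $F\subset E$ with $F^{**}=E$ and $C_F=Z$, and twisted presentations $\DD_i$ of $F_i$ and $\DD$ of $F$ on fixed smooth bundles, such that $\DD_i\to\DD$ in $C^\infty$.
\end{theorem}

\subsection{Transplanting a bubble}
Let $p$ be a point of $Z$ of multiplicity $m$. Take a bidisc $D(4)$ centered at $p$ that contains no other point of $Z$, and trivialize $E$ on it. On an exhaustion of $D(4)\setminus\{0\}$ we have $\pp_{F_i}=\pp+a_i$ with $a_i\to0$. Let $\FF=\mathbb P^1\times\mathbb P^1$, and write $\cO(k)$ for $\cO(k,k)$.

\begin{lemma}\label{lem-transplant}
For large $i$, the restriction of $F_i$ to a neighborhood of $\overline{D(3)}$ extends to a sheaf $\widetilde F_i$ on $\FF$ with the following properties.
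\begin{enumerate}
\item Over an exhaustion of $\FF\setminus\{0\}$ there are smooth trivializations in which $\pp_{\widetilde F_i}=\pp+\tilde a_i$, with $\tilde a_i\to0$ in $C^\infty_{loc}$. Near $\overline{D(3)}$ they differ from the given ones by maps tending to the identity.
\item $\widetilde F_i$ is semistable for $\cO(1)$, and $\chi(\FF,\widetilde F_i(k))=r(k+1)^2-m$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\{2<|z|<7/2\}\times\{|w|<7/2\}$ there are holomorphic frames tending to the identity. We cut them off in $z$ and use them to change the trivialization. We may then assume that $a_i=0$ on this set for $|z|>5/2$. Gluing in the trivial bundle extends the sheaf to $\mathbb P^1\times\{|w|<7/2\}$.

For $2<|w|<7/2$, the equation $\partial_{\bar z}g+(a_i)_{\bar z}\,g=0$ on $\mathbb P^1$ has a unique solution with $g(\infty,w)=\mathrm{Id}$, and this solution tends to the identity. In the frame $g$, only the $d\bar w$-component of $a_i$ remains. By integrability it is holomorphic in $z$, and it vanishes at $z=\infty$. So it is zero, and $g$ is a holomorphic frame. Cutting off in $w$ and gluing in the trivial bundle once more gives (1).

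We have $c_1(\widetilde F_i)=0$, since $H^2(\FF)\to H^2(\FF\setminus D(1))$ is injective. By Chern--Weil theory and Proposition \ref{prop-I}(3),
\[
c_2(\widetilde F_i)=I_1(F_i,d+\tilde a_i)+o(1)\longrightarrow m.
\]
So $c_2(\widetilde F_i)=m$ for large $i$, and Riemann--Roch gives the Hilbert polynomial. Finally, $\widetilde F_i$ is trivial on the lines of both rulings near infinity. A subsheaf therefore has non-positive degree on the general line of each ruling, which gives semistability.
\end{proof}

\subsection{The Hilbert polynomial does not jump}
\begin{proposition}\label{prop-nojump}
After passing to a subsequence, there are a subsheaf $\widetilde F\subset\cO_\FF^r$, whose quotient has length $m$ and is supported at $0$, and presentations
\[
0\to\cO^n\xrightarrow{\varphi_i}\cO^{n+r}\xrightarrow{q_i}F_i\to0,\qquad
0\to\cO^n\xrightarrow{\varphi}\cO^{n+r}\xrightarrow{q}\widetilde F\to0
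\]
near $\overline{D(3)}$. They satisfy $\varphi_i\to\varphi$ uniformly, and $q_i\to q$ smoothly over the shell.
\end{proposition}

\begin{proof}
Semistable sheaves with fixed Hilbert polynomial form a bounded family \cite[Theorem 3.3.7]{HL}. So there is $k_0$ such that, for all $k\geq k_0$ and all $i$, the sheaf $\widetilde F_i(k)$ is globally generated and
\[
h^0(\widetilde F_i(k))=r(k+1)^2-m.
\]
Choose orthonormal bases of these spaces for the $L^2$-norm on $\FF\setminus D(2)$. By Lemma \ref{lem-hartogs}(2) and a diagonal argument, they converge away from $0$ to orthonormal families in $H^0(\FF,\cO(k)^r)$. Let $V_k$ be the span of the limits. It has codimension exactly $m$, and $H^0(\cO(1))\cdot V_k\subset V_{k+1}$.

The graded module $\bigoplus V_k$ defines a subsheaf $\widetilde F\subset\cO^r$ with $H^0(\widetilde F(k))=V_k$ for large $k$. Thus $\widetilde F$ has colength $m$, and it has the same Hilbert polynomial as $\widetilde F_i$.

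Fix $k_1\geq k_0$ such that $V_{k_1}$ generates $\widetilde F(k_1)$. Our bases give surjections
\[
q_i:\cO(-k_1)^N\to\widetilde F_i,\qquad q:\cO(-k_1)^N\to\widetilde F,
\]
with $q_i\to q$ away from $0$. The Quot scheme is projective, so we may assume that the kernels $\cK_i$ of $q_i$ converge in it to a subsheaf $\cK$. For large $k$, the sheaf $\cK(k)$ is generated by its sections, and each of them is a limit of sections of $\cK_i(k)$. These limits are annihilated by $q$ away from $0$, hence everywhere. So $\cK\subset\ker q$. The two sheaves have the same Hilbert polynomial, and therefore $\cK=\ker q$.

Since $\widetilde F$ is torsion-free, $\cK$ is locally free. The universal kernel is flat, so it is locally free near this fiber. Trivializing it over any closed bidisc gives presentations with $\varphi_i\to\varphi$.

It remains to locate the support of $\cO^r/\widetilde F$. Suppose it contains a point $y\neq0$. Take a small bidisc centered at $y$ that contains neither $0$ nor another point of the support. By Proposition \ref{prop-I}(2), $I_1(\widetilde F_i,d+\tilde a_i)$ on this bidisc tends to $I_1(\widetilde F,d)$, which is the length of $\cO^r/\widetilde F$ at $y$. But $\tilde a_i\to0$ on the entire bidisc, so the limit is zero. This is a contradiction.
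\end{proof}

\subsection{Proof of Theorem \ref{thm-twisted}}
Apply Proposition \ref{prop-nojump} at each point of $|Z|$. After adding trivial summands, we may use the same $n$ at all points. Let $F\subset E$ be equal to $\widetilde F$ on each bidisc and to $E$ elsewhere.

Let $K$ be the trivial holomorphic bundle of rank $n$ on $X$. Over the shells, choose smooth splittings of $q_i$ that converge to a splitting of $q$. Use them to glue $\cO^{n+r}$ on the bidiscs to $K\oplus F_i$ on $X'$. This gives smooth bundles $V_i$ and maps $\varphi_i:K\to V_i$.

Over a shell, the $\pp$-operator of $\cO^{n+r}$ is upper triangular. Its off-diagonal entry $b_i\in\Omega^{0,1}(\Hom(F_i,K))$ is $\pp$-closed. Replace $b_i$ with $\chi b_i$, and extend the operator to the rest of $X'$ as a direct sum. Let $\beta_i$ be $\pp\chi\wedge b_i$ composed with the projection to $F_i$. This is a twisted presentation of $F_i$, and the same construction applies to $F$. The gluing maps converge, so we can identify each $V_i$ with $V$ in such a way that $\DD_i\to\DD$. \qed

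\section{Construction of holomorphic coordinates}\label{sec-coord}

\subsection{Normal forms}
Fix a finite set $P$, bidiscs around its points, and a polystable bundle $\bE$. Write $\bE=\bigoplus_\alpha E_\alpha\otimes W_\alpha$ with the $E_\alpha$ stable and pairwise non-isomorphic. Then
\[
R=H^0(X,\End\bE)=\bigoplus_\alpha\End W_\alpha
\]
consists of parallel endomorphisms. Using the Hermitian--Einstein connection to define the norms, consider the Hilbert spaces
\[
\mathcal A=H^6(X',\Lambda^{0,1}\otimes\End\bE),\qquad
\mathcal G=\{u\in H^6(X',\End\bE):\pp u\in\mathcal A\}.
\]
With the graph norm, $\mathcal G$ is a Banach algebra.

By Hartogs' theorem, the kernel of $\pp:\mathcal G\to\mathcal A$ is $R$. Its range is closed by Lemma \ref{lem-hartogs}(1). Let $\Pi:\mathcal G\to R$ be the orthogonal projection, and let $\Sigma\subset\mathcal A$ be the orthogonal complement of the range. Let $T:\mathcal A\to\ker\Pi$ be the bounded operator with
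\[
T\pp=1-\Pi,\qquad\ker T=\Sigma.
\]
Unitary elements of $R$ act isometrically on both sides, commute with $\pp$, and span $R$. Hence $\Pi$ and $T$ are linear for both left and right multiplication by $R$.

Let $e\in R$ be an orthogonal projection, and let $F$ be a sheaf that is locally free near $X'$. We say that $F$ is \emph{$\epsilon$-close to $e\bE$} if some smooth isomorphism $e\bE\to F$ near $X'$ pulls $\pp_F$ back to $\pp+b$ with $\|b\|<\epsilon$. A \emph{normal form} of $F$ is an isomorphism $\iota:e\bE\to F$ over $X'$, with $\iota$ and $\pp\iota$ of class $H^6$, that pulls $\pp_F$ back to $\pp+a$ with $a\in e\Sigma e$ and $\|a\|<\delta$.

\begin{lemma}\label{lem-normal}
There are $\epsilon,\delta>0$ such that the following hold.
\begin{enumerate}
\item Every sheaf that is $\epsilon$-close to some $e\bE$ has a normal form, which depends holomorphically on $b$.
\item Let $F,F'$ have normal forms $(\iota,a)$, $(\iota',a')$. For any holomorphic map $h:F\to F'$, the map $u=(\iota')^{-1}h\iota$ lies in $R$, and $a'u=ua$.
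\end{enumerate}
\end{lemma}

\begin{proof}
For (2), we have $\pp u+a'u-ua=0$. Write $u=\sigma+u'$ with $\sigma=\Pi u$. Since $T$ is $R$-bilinear and $Ta=Ta'=0$,
\[
u'=T\pp u=-T(a'u-ua)=-T(a'u'-u'a).
\]
Thus $\|u'\|\leq C\delta\|u'\|$, and $u'=0$ if $\delta$ is small.

For (1), solve $T(u^{-1}\pp u+u^{-1}bu)=0$ for $u=e+v$ with $v\in e(\ker\Pi)e$. The derivative in $v$ at $v=0$, $b=0$ is the identity, so the holomorphic implicit function theorem applies. There are finitely many $e$ up to unitary conjugacy, so one $\epsilon$ works for all of them.
\end{proof}

We fix these constants. By bilinearity, $\Sigma=\bigoplus\Sigma_{\beta\alpha}\otimes\Hom(W_\alpha,W_\beta)$ for separable Hilbert spaces $\Sigma_{\beta\alpha}$. Choose orthonormal bases of them. The coefficients of $a\in e\Sigma e$ then define a representation on $\bigoplus eW_\alpha$ of a quiver with vertices $\alpha$ and countably many arrows.

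Subrepresentations correspond to parallel subbundles $\bigoplus E_\alpha\otimes W'_\alpha$ of $e\bE$ preserved by $a$. Lemma \ref{lem-normal}(2) says that holomorphic maps induce maps of representations. The \emph{character} of $a$ is the collection of traces of all closed paths, including the paths of length zero. It is additive in exact sequences. Two semisimple representations with the same character are isomorphic.

Trivialize each $E_\alpha$ holomorphically on each bidisc, so that $R$ acts by constant matrices. Then $\nabla_a=d+a$ defines a connection on $F$ over each shell.

\begin{definition}
For a sheaf $F$ with a normal form, $\Phi(F)$ is the countable collection consisting of the character of $a$ and the numbers $I_f(F,\nabla_a)$. Here $f$ runs over the monomials $z^jw^k$ on each bidisc. For an ideal instanton $(V,Z)$ with $|Z|\cap X'=\emptyset$, we put $\Phi(V,Z)=\Phi(F)$, where $F\subset V$ is any subsheaf with cycle $Z$.
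\end{definition}

By Lemma \ref{lem-normal}(2), two normal forms of $F$ are conjugate by an element of $R$. So $\Phi(F)$ is well defined.

\begin{lemma}\label{lem-Phi}
The components of $\Phi$ have the following properties.
\begin{enumerate}
\item In a flat family, $\epsilon$-closeness to $e\bE$ is an open condition, and $s\mapsto\Phi(\cF_s)$ is holomorphic where it holds.
\item The ideal instantons $(V,Z)$ with $|Z|\cap X'=\emptyset$ and $V$ $\epsilon$-close to $e\bE$ form an open subset of $\Mb$, on which $\Phi$ is continuous.
\item Let $G$ be the graded sheaf of a filtration of $F$ with torsion-free quotients. If both $F$ and $G$ have normal forms, then $\Phi(F)=\Phi(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (2) follow from Lemma \ref{lem-normal}(1), together with parts (2) and (3) of Proposition \ref{prop-I}.

For (3), write $G=\bigoplus G_j$. By Lemma \ref{lem-normal}(2), the projections onto the $G_j$ are idempotents of $R$ that commute with the normal form of $G$. Restricting to their images gives normal forms $a_j$ of the $G_j$, and $\Phi(G)=\sum\Phi(G_j)$.

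By the same lemma, the inclusion $G_1\to F$ identifies $a_1$ with a subrepresentation of the normal form $a$ of $F$. Let $e_1\leq e$ be the orthogonal projection onto it. Then $(e-e_1)a(e-e_1)$ lies in $\Sigma$ and has norm at most $\|a\|$, so it is a normal form of $F/G_1$. Additivity of characters and Proposition \ref{prop-I}(1) give $\Phi(F)=\Phi(G_1)+\Phi(F/G_1)$. We conclude by induction.
\end{proof}

\subsection{Separation of ideal instantons}
From now on we treat Theorems \ref{thm-kahler} and \ref{thm-gauduchon} together. If $\omega$ is K\"ahler, let $\cN=\Mb$, and call a sheaf with invariants $(r,\mathcal L,c)$ \emph{admissible} if it is semistable. Otherwise let $\cN=\Mb^*$, and call it admissible if it is stable.

Given $(E,Z)\in\cN$, take $\bE=E$ and $P=|Z|$. Let $\cU$ be the open neighborhood of $(E,Z)$ in Lemma \ref{lem-Phi}(2), with $e=1$. If $E$ is stable, then $R=\mathbb C$. By Lemma \ref{lem-normal}(2), every bundle $V$ occurring in $\cU$ is then simple, and being polystable it is stable. So $\Mb^*$ is open, and $\cU\subset\cN$ in both cases.

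\begin{proposition}\label{prop-sep}
For $(V,Z')\in\cU$, the normal form of $V$ is a semisimple representation. It is simple if and only if $V$ is stable. The map $\Phi$ is injective on $\cU$.
\end{proposition}

\begin{proof}
If $E$ is stable, the representation $a$ is one-dimensional and the first two claims are clear. So suppose $\omega$ is K\"ahler.

A subrepresentation is a parallel subbundle $E'\subset E$ such that $\iota(E')$ is a holomorphic subbundle of $V$ over the interior of $X'$. Meromorphic functions extend from the shell to the bidisc. Applying this to Pl\"ucker coordinates, we extend $\iota(E')$ to a saturated subsheaf $G\subset V$. The map $H^2(X,\mathbb R)\to H^2(X',\mathbb R)$ is injective, so $c_1(G)=c_1(E')$. On a K\"ahler surface the degree is topological, so $G$ has slope $\mu$. Since $V$ is polystable, $G$ is a direct summand.

By Lemma \ref{lem-normal}(2), a projection of $V$ onto $G$ gives an invariant complement to the subrepresentation. So $a$ is semisimple. Conversely, a proper summand of $V$ gives a proper subrepresentation. Thus $a$ is simple exactly when $V$ is stable.

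Now suppose $\Phi(V_1,Z_1)=\Phi(V_2,Z_2)$. The normal forms have the same character, so they are conjugate. Hence $V_1\cong V_2$ over $X'$, and this isomorphism extends to $X$ by Hartogs' theorem. It preserves the connections on the shells. Equality of the numbers $I_f$ then says that, on each bidisc, $f(Z_1)=f(Z_2)$ for every monomial $f$. So $Z_1=Z_2$.
\end{proof}

\subsection{Flat families}
\begin{proposition}\label{prop-cont}
In a flat family of sheaves with invariants $(r,\mathcal L,c)$, admissibility is an open condition, and $s\mapsto\gamma(\cF_s)$ is continuous on the admissible locus.
\end{proposition}

\begin{proof}
Let $F=\cF_{s_0}$ be admissible, let $s_i\to s_0$, and put $F_i=\cF_{s_i}$. It suffices to prove both claims along a subsequence.

\medskip\noindent\emph{Step 1: $F_i$ is admissible.}
On small bidiscs around the singular points of $F$, give $F_i$ the quotient metric from \eqref{eq-pres}. Patch it with metrics that converge smoothly outside the bidiscs. The curvature is then bounded below by $-C\omega$ in the sense of Griffiths, uniformly in $i$. This bound passes to any torsion-free quotient $Q$ of $F_i$, away from finitely many points. The local weights of the induced metric on $\det Q$ extend across these points as quasi-plurisubharmonic functions. Hence $\deg Q\geq-C'$.

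Filter $F_i$ with stable quotients $G_{i,1},G_{i,2},\dots$ of non-increasing slopes. The last slope is bounded below and the weighted average is $\mu$, so all the slopes are bounded. Also
\[
-\mathrm{ch}_2\Big(\bigoplus_jG_{i,j}^{**}\Big)\leq-\mathrm{ch}_2(F_i),
\]
and the right side is constant. By \eqref{eq-energy}, the Hermitian--Einstein connections on the $G_{i,j}^{**}$ have curvature bounded in $L^2$.

By Theorem \ref{thm-uhl}, we may assume that $G_{i,1}^{**}$ converges outside a finite set to a polystable bundle $G$. Its slope is $\lim\mu(G_{i,1})\geq\mu$. By Lemma \ref{lem-hartogs}(2), the normalized inclusions $G_{i,1}\to F_i$ converge to a nonzero map $G\to F^{**}$. Since $F^{**}$ is semistable, $G$ has slope $\mu$.

If $F$ is stable, this map is generically surjective. Then $G_{i,1}$ has rank $r$, and $F_i$ is stable. If $\omega$ is K\"ahler, the curvature bound leaves finitely many possibilities for $c_1(G_{i,1})$. The slopes $\mu(G_{i,1})$ are then eventually equal to $\mu$, and $F_i$ is semistable.

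\medskip\noindent\emph{Step 2: $\gamma(F_i)\to\gamma(F)$.}
Let $\gamma(F)=(E,Z)$, and assume $\gamma(F_i)\to(E',Z')$. We use the functions $\Phi$ attached to $\bE=E\oplus E'$ and $P=|Z|\cup|Z'|$.

Split the Jordan--H\"older filtration of $F$ smoothly near $X'$. This identifies $F$ with $E$, with a strictly upper triangular $b$. Rescaling the factors by constants makes $b$ as small as we like. So $F$ is $\epsilon$-close to $E$, and so is $F_i$ for large $i$. On the other hand, $\gr F_i$ is $\epsilon$-close to $E'$ for large $i$. Lemma \ref{lem-Phi} now gives
\[
\Phi(E,Z)=\Phi(F)=\lim\Phi(F_i)=\lim\Phi(\gr F_i)=\Phi(E',Z').
\]
Both $E$ and $E'$ have normal form $a=0$. The paths of length zero give $E\cong E'$. The numbers $I_f$ reduce to $f(Z)$ and $f(Z')$ on each bidisc, so $Z=Z'$.
\end{proof}

Applied to a constant family, Step 2 also shows that $\gamma(F)$ does not depend on the filtration.

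\begin{corollary}\label{cor-hol}
For every flat family of admissible sheaves, the components of $\Phi\circ\gamma$ are holomorphic on the open set $\gamma^{-1}(\cU)$.
\end{corollary}

\begin{proof}
Suppose $\gamma(\cF_s)\in\cU$. Then $\gr\cF_s$ is $\epsilon$-close to $E$. By the rescaling in Step 2, so is $\cF_s$. Hence $\Phi(\gamma(\cF_s))=\Phi(\cF_s)$ by Lemma \ref{lem-Phi}(3), and Lemma \ref{lem-Phi}(1) applies.
\end{proof}

\section{The complex structure}\label{sec-complex}

\subsection{Boundedness}
\begin{proposition}\label{prop-bdd}
Let $\cK\subset\cN$ be compact. There are a flat family $\cF$ of admissible sheaves over a weakly normal space $S$ and a compact set $L\subset S$ with the following property. Every sheaf $F$ with $(F^{**},C_F)\in\cK$ is isomorphic to $\cF_s$ for some $s\in L$.
\end{proposition}

\begin{proof}
Let $\mathcal P$ be the set of twisted presentations of such sheaves. There are countably many pairs of smooth bundles up to isomorphism, so $\mathcal P$ is a separable metric space in the $C^\infty$ topology.

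For $\DD\in\mathcal P$, take the family of Lemma \ref{lem-kur} and restrict it to the analytic subset where the determinant is $\mathcal L$. By Proposition \ref{prop-cont}, we may shrink the base so that all fibers are admissible. Choose a compact neighborhood $L_\DD$ of the base point. The sheaves of all presentations in some neighborhood of $\DD$ in $\mathcal P$ occur over $L_\DD$. Countably many of these neighborhoods cover $\mathcal P$. Let $L_1,L_2,\dots$ be the corresponding compact sets.

Suppose that for each $i$ some $F_i$ as in the statement does not occur over $L_1\sqcup\dots\sqcup L_i$. Along a subsequence, $(F_i^{**},C_{F_i})$ converges in $\cK$. By Theorem \ref{thm-twisted}, a further subsequence has twisted presentations that converge in $\mathcal P$. These eventually lie in one member of our cover, which is a contradiction. So finitely many families suffice. Let $S$ be the weak normalization of their disjoint union.
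\end{proof}

\subsection{Proof of Theorems \ref{thm-kahler} and \ref{thm-gauduchon}}
Let $\widehat\cO$ be the sheaf of continuous functions $h$ on $\cN$ such that $h\circ\gamma$ is holomorphic for every flat family of admissible sheaves over a weakly normal base. Let $\cO_\cN\subset\widehat\cO$ consist of those $h$ that are also holomorphic on $\M_c^{\rm st}$. We show that $(\cN,\cO_\cN)$ is a complex space with the stated properties.

Fix $x=(E,Z)\in\cN$, with $\cU$ and $\Phi$ as in Proposition \ref{prop-sep}. Let $\cK\subset\cU$ be a compact neighborhood of $x$, and take $S$ and $L$ from Proposition \ref{prop-bdd}. Replace $S$ with $\gamma^{-1}(\cU)$ and $L$ with $L\cap\gamma^{-1}(\cK)$. Then $\gamma(L)=\cK$.

\medskip\noindent\emph{Step 1: local charts.}
Let $\Phi_N$ consist of the first $N$ components of $\Phi$. By Corollary \ref{cor-hol}, the sets
\[
\{(s,s')\in S\times S:\Phi_N\gamma(s)=\Phi_N\gamma(s')\}
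\]
form a decreasing sequence of analytic sets. This sequence is stationary near $L\times L$. Since $\Phi$ is injective, $\Phi_N$ is injective on $\cK$ for large $N$.

Choose a ball $B\subset\mathbb C^N$ centered at $\Phi_N(x)$ and disjoint from $\Phi_N(\partial\cK)$. The set $\cU_1=\cK\cap\Phi_N^{-1}(B)$ is open in $\cN$, and $\Phi_N$ maps it homeomorphically onto a closed subset $Y$ of $B$. The holomorphic map $\Phi_N\gamma:\gamma^{-1}(\cU_1)\to B$ has image $Y$. It is semi-proper, because $L$ is compact and $\gamma(L)=\cK$. By Theorem \ref{thm-kuh}, $Y$ is analytic. We identify $\cU_1$ with $Y$.

\medskip\noindent\emph{Step 2: $\widehat\cO=\widehat\cO_Y$ on $\cU_1$.}
By Corollary \ref{cor-hol}, every admissible family maps holomorphically to $Y$ over $\cU_1$. If its base is weakly normal, the map lifts to the weak normalization. So $\widehat\cO_Y\subset\widehat\cO$. Conversely, let $h$ be a local section of $\widehat\cO$. Its graph is the image of the semi-proper holomorphic map $(\Phi_N,h)\circ\gamma$ on an open subset of $S$. By Theorem \ref{thm-kuh} the graph is analytic, so $h$ is a section of $\widehat\cO_Y$.

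\medskip\noindent\emph{Step 3: the boundary is analytic.}
The set $S_1\subset S$ where $\cF_s$ is not locally free is analytic. If $s\in S_1$, then $\gr\cF_s$ is not locally free either, so $\gamma(s)\notin\M_c$. Conversely, each point of $\cK\setminus\M_c$ comes from a sheaf that is not locally free, so it lies in $\gamma(L\cap S_1)$. By Theorem \ref{thm-kuh}, $\cU_1\setminus\M_c$ is analytic.

By Burnside's theorem, a representation on a space $W$ is simple if and only if the paths span $\End W$. Equivalently, the matrix $(\tr(\pi\pi'))$, indexed by paths $\pi,\pi'$, has rank $(\dim W)^2$. By Proposition \ref{prop-sep}, the reducible locus is therefore cut out by polynomials in the components of $\Phi$. Hence $\cU_1\setminus\M_c^{\rm st}$ is analytic too.

\medskip\noindent\emph{Step 4: the structure on the stable locus.}
Let $\cO'\subset\widehat\cO_Y$ be the $\cO_Y$-algebra generated by all components of $\Phi$. It is an increasing union of coherent subsheaves of $\widehat\cO_Y$, so it is coherent. Thus $(\cU_1,\cO')$ is a reduced complex space. We claim that it agrees with the usual structure on $\M_c^{\rm st}\cap\cU_1$.

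The identity map from the usual structure is holomorphic by Corollary \ref{cor-hol}, and it is a homeomorphism. So it suffices to show that it is injective on Zariski tangent spaces. Let $v$ be a tangent vector at a stable bundle $V$ along which all components of $\Phi$ have zero derivative. Let $\rho$ be the representation of the path algebra given by the normal form $a$ of $V$, and let $\dot\rho$ be its derivative along $v$. Then $\tr\dot\rho=0$.

If $\rho(\pi)=0$, then $\tr(\dot\rho(\pi)\rho(\pi'))=\tr\dot\rho(\pi\pi')=0$ for all $\pi'$. Since $\rho$ is onto $\End W$, this gives $\dot\rho(\pi)=0$. So $\dot\rho$ descends to a derivation of $\End W$, which is inner. It annihilates the vertex idempotents, so it is given by some $\sigma\in R$. Therefore
\[
\dot a=[a,\sigma]=(\pp+[a,\cdot])\sigma .
\]
This says that a Dolbeault representative of $v\in H^1(X,\End V)$ is exact over $X'$. It is also exact on each bidisc. The two primitives differ on the shell by a holomorphic section, which extends to the bidisc by Hartogs' theorem. So $v=0$, which proves the claim.

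\medskip\noindent\emph{Step 5: conclusion.}
By Step 4, $\cO_\cN/\cO'$ is the subsheaf of $\widehat\cO_Y/\cO'$ formed by the sections supported in $\cU_1\setminus\M_c^{\rm st}$. This set is analytic by Step 3, so the subsheaf is coherent \cite{ST}. Hence $\cO_\cN$ is a coherent $\cO_Y$-algebra lying between $\cO_Y$ and $\widehat\cO_Y$. It follows that $(\cU_1,\cO_\cN)$ is a reduced complex space.

It induces the usual structure on $\M_c^{\rm st}$ by Step 4. The maps $\gamma$ are holomorphic by the definition of $\widehat\cO$. Finally, the complement of $\M_c$ is analytic, so the closure of $\M_c$ is a union of irreducible components of $\cN$. \qed

\subsection{Proof of Corollary \ref{cor-proper}}
By Step 1 of the proof of Proposition \ref{prop-cont}, stability is an open condition. So the stable sheaves form an open subset of the moduli space of simple sheaves \cite{KO}. This subset is Hausdorff, by semicontinuity and the fact that a nonzero map between stable sheaves with the same invariants is an isomorphism. The map $\gamma$ is continuous by Proposition \ref{prop-cont}, and it is onto $\Mb^*$.

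Let $\cK\subset\Mb^*$ be compact, and take $L$ from Proposition \ref{prop-bdd}. The preimage of $\cK$ is the image of the compact set $L\cap\gamma^{-1}(\cK)$ under the classifying map, so it is compact. \qed

\section{Discussion and questions}\label{sec-disc}

\subsection{The role of the K\"ahler condition}
Theorem \ref{thm-flat} holds at reducible limits for every Gauduchon metric. The K\"ahler condition was used only in Propositions \ref{prop-sep} and \ref{prop-cont}, to know that the degree of a subsheaf depends only on its first Chern class. Without it, the summands of a polystable bundle can change degree under deformation. Polystability is then no longer equivalent to semisimplicity of the normal form.

\subsection{Further questions}
We have worked with reduced spaces, and we do not address nilpotent structure along the boundary. We have also not constructed a metric on $\Mb$. In the projective case, the compactification is projective \cite{Li}, which suggests the following.

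\begin{problem}
If $X$ is K\"ahler, is $\Mb$ a K\"ahler space, with a K\"ahler class given by Donaldson's $\mu$-map applied to $[\omega]$?
\end{problem}

In higher dimensions, bubbling takes place along subvarieties of codimension two, and the local transplantation of Section \ref{sec-flat} is no longer available.

\begin{problem}
Is the compactification of the moduli space of Hermitian--Yang--Mills connections a complex space over every compact K\"ahler manifold, as it is over projective manifolds \cite{GSTW}?
\end{problem}

\end{document}
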